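\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\FF}{\mathscr F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}
\newcommand{\HF}{H_{\mathrm F}}
\newcommand{\NF}{N_{\mathrm F}}
\newcommand{\one}{\mathbf 1}
\newcommand{\slow}{\mathrm{slow}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\mn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ran}{Ran}
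\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\begin{center}
{\Large\bf Asymptotic completeness for the $N$-body Pauli--Fierz model\\[3pt]
in the dipole approximation}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider $N$ particles with Coulomb-like forces, coupled to the quantized radiation field in the dipole approximation. We prove asymptotic completeness at all energies and all couplings, with all break-up and rearrangement channels. If the forces are repulsive at large distances, no infrared regularization is needed, and the asymptotic states carry Bloch--Nordsieck clouds. For forces of arbitrary sign, as in atoms and molecules, we need an arbitrarily small infrared cutoff.
\end{abstract}

\section{Introduction}

This paper is about collisions of particles that radiate. De Roeck, Griesemer and Kupiainen \cite{DGK} proved that a weakly coupled finite-level atom, under a Fermi Golden Rule condition, always decays into its ground state and freely moving massless bosons. Such an atom cannot break up. We prove asymptotic completeness for systems of any number of particles, which may bind, disintegrate, exchange constituents and capture each other by emitting light. There is no condition on the energy, on the size of the charges, or on the spectra of subsystems.

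We first describe the physical model. A more general setting follows in the next section. On $L^2(\R^{3N})\otimes\FF$, with $\FF$ the photon Fock space, let
\begin{equation}\label{PF}
H_{\rm PF}=\sum_{j=1}^N\frac{(p_j-e_jA)^2}{2m_j}+\HF+\sum_{i<j}V_{ij}(x_i-x_j)+\sum_jV_{0j}(x_j).
\end{equation}
Here $\HF$ is the energy of the free massless field, and
\[
A=\sum_{\lambda=1,2}\int\frac{\hat\phi(|k|)}{\sqrt{2|k|}}\,\epsilon_\lambda(k)\big(a_\lambda^*(k)+a_\lambda(k)\big)\,dk
\]
is the vector potential at the origin. The ultraviolet cutoff $\hat\phi$ is, for instance, a Gaussian. The potentials are smooth, as they are for extended charges, and decay at least like $1/|x|$. We treat two situations.
\begin{itemize}
\item[(R)] Each non-zero potential has a repulsive Coulomb-like tail. It is arbitrary at short distances, and \emph{there is no infrared regularization}. An example is a system of protons and $\alpha$-particles with nuclear attraction.
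\item[(I)] The potentials have arbitrary signs, as for electrons and nuclei, and $\hat\phi$ vanishes in some neighbourhood of $0$.
\end{itemize}
In both cases we show that every solution of the Schr\"odinger equation is asymptotic in norm to a superposition of states
\begin{equation}\label{asy}
\cW(u_t\,qp_a)\;e^{-iS_a(t,p_a)}f\otimes\cW(e^{-it\omega}k)\,e^{-itE}\Psi_E .
\end{equation}
Here $a$ is a decomposition of the particles into clusters, and $\Psi_E$ is a bound state of their internal motion coupled to the field. The wave packet $f$ describes the centres of mass, which have momenta $p_a$ and move with Dollard's phase $S_a$. The Weyl operator $\cW(e^{-it\omega}k)$ creates free radiation, and $\cW(u_t\,qp_a)$ creates the cloud of Bloch and Nordsieck \cite{BN}. If $\hat\phi(0)\ne0$ and the clusters carry a current, the cloud contains on the order of $\log t$ photons. So the time-independent photon bound on which \cite{DGK} rests is not available.

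The proof has three main ingredients. In a suitable frame the field acts on the particles through a shift of their positions of size $t^{1/2}$, and this is small enough for the geometric methods of $N$-body theory. The first ingredient is a no-return estimate in this frame. It reduces the problem to the \emph{slow} states of each subsystem, those with $x/t\to0$. It also shows, in case (R), that slow states satisfy
\begin{equation}\label{key1}
\one(|x|\ge t^{\kappa})\Psi_t\to0\qquad\text{for every }\kappa>3/5 .
\end{equation}
The second ingredient is a bound on sojourn times: in case (R),
\begin{equation}\label{key2}
\int_0^{R^{31/20}}\|\one(R\le|x|\le2R)\Psi_t\|^2dt\lesssim R^{3/2}.
\end{equation}
The ranges of these two estimates overlap, so slow states remain localized in the mean. It is essential that the exponent in \eqref{key1} lies below the value $2/3$ of general Coulomb systems. The third ingredient is that a localized system moves much less than a distance $S$ in time $S$. This gain of a small power removes the logarithmic infrared divergence from the photons that have not yet left. A compactness argument then identifies the slow states as bound states plus free radiation. No Mourre estimate is used.

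We end with earlier work. The model \eqref{PF} was introduced, for one electron, by Pauli and Fierz \cite{PF} to study the infrared catastrophe, and Blanchard \cite{Bl} constructed its asymptotic states. Completeness was proved for a harmonically bound electron by Arai \cite{Ar}, and for small perturbations of it by Spohn \cite{Sp}. With massive bosons or an infrared cutoff, and without the dipole approximation, it is known for confined particles \cite{DG}, below the ionization threshold \cite{FGS1,FGS3}, and for one slow free electron \cite{FGS2}. For massless bosons it was obtained for spin-boson models in \cite{DGK,FS}, using \cite{DK}. For atoms below the ionization threshold there are conditional results \cite{FS,GK}; see also \cite{Ge}. Infraparticle scattering states of one electron were constructed in \cite{CFP}. We know of no earlier completeness theorem in which three or more particles, coupled to a quantized field, can form and break up clusters.

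Without the field, $N$-body completeness is due to Sigal and Soffer \cite{SS1} for short-range forces, and to Derezi\'nski \cite{De} for long-range forces; see also \cite{SS2}. We use the convex functions of Graf \cite{Gr}, Yafaev \cite{Ya} and Derezi\'nski, and we follow Derezi\'nski's scheme of an asymptotic velocity combined with a bound on the size of clusters. The use of repulsion goes back to Lavine \cite{La}. The moving frame is that of Pauli, Fierz and Kramers. We add negative frequencies to the field as in \cite{JP}, and we separate incoming from outgoing photons in the spirit of Enss \cite{En}. Compactness of local reduced states and the partial scalar product with a bound state are used in \cite{DGK}.

\section{Assumptions and Results}

\subsection{Notations}

Let $\fk$ be a separable Hilbert space with a complex conjugation. The one-photon space is $\fh=L^2(\R_+,d\omega;\fk)$, and $\FF$ is its symmetric Fock space, with vacuum $\Omega$. We put
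\[
\HF=d\Gamma(\omega),\quad\NF=d\Gamma(1),\quad\Phi(f)=a^*(f)+a(f),\quad\cW(f)=e^{a^*(f)-a(f)} .
\]
We fix a smooth radial function $0\le\chi_1\le1$, equal to $1$ for $|x|\le1/2$ and to $0$ for $|x|\ge1$, and set $\chi_R(x)=\chi_1(x/R)$. We write $\re B=(B+B^*)/2$ and $\ip x=(1+|x|^2)^{1/2}$. The symbol $\lesssim$ means $\le$ up to a constant. In estimates, $\eta>0$ is a small exponent and $n$ a large integer, and both may change from line to line.

\subsection{Model and Assumptions}

Let $X$ be a finite-dimensional Euclidean space and $p=-i\nabla_x$. We are given finitely many non-zero subspaces $X^i$, with orthogonal projections $x\mapsto x^i=\pi^ix$, and real functions $V_i$ on $X^i$. Let $q$ be a linear map from $X$ into the real vectors of $\fk$. Let $\rho$ be a real, even Schwartz function, and $g=\omega^{1/2}\rho$. On $\HH=L^2(X)\otimes\FF$ we consider
\begin{equation}\label{H}
H=\tfrac12p^2+\HF-\Phi(g\,qp)+\|\rho\|^2_{L^2(\R_+)}|qp|^2+V(x),\qquad V(x)=\sum_iV_i(x^i).
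\end{equation}
The first assumption holds throughout the paper.

\begin{assumption}[Coulomb decay]\label{C}
$V_i$ is smooth and $|\partial^\alpha V_i(y)|\le C_\alpha\ip y^{-1-|\alpha|}$ for all $\alpha$.
\end{assumption}

For the main theorem we need \emph{one} of the next two.

\begin{assumption}[Repulsive tails]\label{Rep}
There is $c>0$ such that $-y\cdot\nabla V_i(y)\ge c/|y|$ for all $i$ and all large $|y|$.
\end{assumption}

\begin{assumption}[Infrared cutoff]\label{IR}
$\rho$ vanishes on $[0,\omega_0]$ for some $\omega_0>0$.
\end{assumption}

The following lemma is essentially known \cite{Ar,HS}. We recall the argument in Appendix~\ref{appB}.

\begin{lemma}\label{red}
Let $\hat\phi$ be a real, even Schwartz function whose zero set is empty or an interval $[-\omega_0,\omega_0]$. For all $m_j>0$ and $e_j\in\R$, a unitary operator on $\FF$ transforms $H_{\rm PF}$ into an operator \eqref{H} plus a constant. Here $X=\R^{3N}$ carries a renormalized mass metric, the $V_i$ are the non-zero potentials in \eqref{PF}, and $\rho$ has the same zeros as $\hat\phi$.
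\end{lemma}

A \emph{cluster decomposition} $a$ is a subspace $X^a$ which is a sum of some of the $X^i$, possibly $\{0\}$. Let $X_a=(X^a)^\perp$, with projection $\pi_a$, and write $x=x_a+x^a$ and $p=p_a+p^a$. We write $i\le a$ if $X^i\subset X^a$, and put $V^a=\sum_{i\le a}V_i$ and $I_a=V-V^a$. The sets
\[
X_a^\circ=\{x\in X_a:\ x^i\ne0\text{ for all }i\not\le a\}
\]
form a partition of $X$. The Hamiltonian $H^a$ on $\HH^a=L^2(X^a)\otimes\FF$ is \eqref{H} with $X,V$ replaced by $X^a,V^a$. It describes the internal motion of all clusters together, since they share the field. The closed span of its eigenvectors is $\HH^a_{\rm pp}$.

\subsection{Results}

The cloud and the Dollard phase are given by
\[
u_t=(1-e^{-it\omega})\,\omega^{-1/2}\rho,\qquad S_a(t,\xi)=\tfrac12t\xi^2+\int_0^tI_a(s\xi)\,ds .
\]

\begin{theorem}[Asymptotic completeness]\label{main}
Suppose that Assumption~\ref{Rep} or Assumption~\ref{IR} holds. For $f\in L^2(X_a)$, $k\in\fh$ and $H^a\Psi_E=E\Psi_E$, the limits
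\[
W_\pm\big(f\otimes\Psi_E\otimes\cW(k)\Omega\big)=\lim_{t\to\pm\infty}e^{itH}\,\cW(u_t\,qp_a)\,e^{-iS_a(t,p_a)-itE}\big(f\otimes\cW(e^{-it\omega}k)\Psi_E\big)
\]
exist. They extend to \emph{unitary} operators
\[
W_\pm:\ \bigoplus_aL^2(X_a)\otimes\HH^a_{\rm pp}\otimes\FF\longrightarrow\HH .
\]
In particular the scattering operator $W_+^*W_-$ is unitary.
\end{theorem}

\begin{remark}
We do not prove completeness for attractive tails without an infrared cutoff. In that case Proposition~\ref{clus} still applies. What remains open is whether fragments can separate with zero asymptotic velocity while emitting an unending cascade of ever softer photons. The dipole approximation is used in an essential way, through \eqref{free}.
\end{remark}

\begin{remark}\label{rev}
Complex conjugation on $L^2(X)$, tensored with the second quantization of $f\mapsto-\bar f$, is an antiunitary operator that commutes with $H$ and $x$. So it suffices to consider $t\to+\infty$.
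\end{remark}

\section{Technical tools}

The lemmas of this section are proved in the appendices. Put
\[
\Lambda=1+p^2+\HF,\quad\|\Psi\|_n=\|\Lambda^n\Psi\|,\quad\cD=\bigcap_n\Dom\Lambda^n,\quad\cS=\{\Psi:\ x^\alpha\Psi\in\cD\text{ for all }\alpha\}.
\]
For operators, $A_t=\cO(t^\mu)$ means that for each $k$ there is $n$ with $\|A_t\Psi\|_k\lesssim\ip t^\mu\|\Psi\|_n$. Weak estimates will be turned into norm estimates by
\begin{equation}\label{int}
\|\Psi\|^2\le\|\Lambda^{-n}\Psi\|\,\|\Psi\|_n .
\end{equation}

\subsection{The moving frame}

Define the $X$-valued field $Y_t$ by $\xi\cdot Y_t=\Phi(iu_t\,q\xi)$. Its components commute with each other and with $x$ and $p$. Let $G_t=\cW(u_t\,qp)=e^{-ip\cdot Y_t}$, so that $G_t^*xG_t=x+Y_t$. By $w(t,x)$ we denote a real potential whose $x$-derivatives are continuous in $t$ and satisfy $|\partial_x^\alpha w|\le C_\alpha\ip t^{-1-|\alpha|}$.

\begin{lemma}[Energy bounds]\label{en}
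$H$ is self-adjoint, $\Dom H^n=\Dom\Lambda^n$, and
\begin{equation}\label{free}
e^{-it(H-V)}=e^{-itp^2/2+i\theta(t)|qp|^2}G_t\,e^{-it\HF},\qquad\theta(t)=-\int_0^\infty\rho^2\,\frac{\sin\omega t}{\omega}\,d\omega .
\end{equation}
Here $\theta'$ is a Schwartz function, and $Y_t=\cO(t^{1/2})$. The operators $G_t^{\pm1}$ and the propagator of $H-I_a+w(t,x)$ are bounded in each norm $\|\cdot\|_n$, uniformly in time. They preserve $\cS$. If $\Psi_t$ is the image of $\Psi$ under one of them at time $t$, then $\|x^\alpha\Psi_t\|_k\lesssim\ip t^{|\alpha|}\sum_{\beta\le\alpha}\|x^\beta\Psi\|_n$.
\end{lemma}

By Chebyshev's inequality, for every $k$,
\begin{equation}\label{Y}
\|\one(|Y_t|>L)\Psi\|\lesssim L^{-k}\|\Psi\|_n\qquad\text{if }L\gtrsim\ip t^{3/5}.
\end{equation}
An \emph{$a$-evolution of the first kind} is $G_t^*$ times the propagator of $H-I_a+w$ from time $0$ to time $t$. By \eqref{free} its generator is
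\begin{equation}\label{gen}
\tfrac12p^2+\HF+V^a(x+Y_t)+w(t,x+Y_t)-\theta'(t)|qp|^2 .
\end{equation}
The full evolution $U_0(t)=G_t^*e^{-itH}$ is the case where $a$ is maximal and $w=0$. Let $U_0^a$ be the full evolution of $H^a$. An \emph{$a$-evolution of the second kind} is
\begin{equation}\label{second}
\exp\Big(-\tfrac i2tp_a^2-i\int_0^tw(s,sp_a)\,ds\Big)\otimes U_0^a(t).
\end{equation}
It obeys the same bounds. For both kinds we write $U(t,s)=U(t)U(s)^*$.

\subsection{A convex function}

Let $E=X$ or $E=X^a$. In the next lemma all subspaces and projections are taken inside $E$. Let $\zeta(z)=c\,e^{-1/(1-|z|^2)}\one(|z|<1)$, with integral $1$.

\begin{lemma}[Graf's function]\label{graf}
There are $R_0>2$, a map $z\mapsto b(z)$ from $E$ to the cluster decompositions, and smooth convex functions $r,\hat r$ on $E$ with the following properties.
\begin{enumerate}
\item If $|z^i|\le4$ then $i\le b(z)$. Moreover $|z^{b(z)}|\le R_0-2$.
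\item $|y|\le r(y)\le|y|+C$. The functions $\nabla r$ and $r-y\cdot\nabla r$ are bounded with all their derivatives.
\item $\pi^i\nabla r(y)=0$ if $|y^i|\le3$.
\item $\ip y^3\nabla^2r(y)\gtrsim\int\zeta(y-z)\pi_{b(z)}\,dz\ge\nabla r(y)\otimes\nabla r(y)$.
\item Let Assumption~\ref{Rep} hold, and let $E=X^a$, $L\ge1$, $|y'-y|\le1$. Then $-\nabla r(y)\cdot\nabla V^a(Ly')$ is non-negative, and it is $\gtrsim L^{-2}$ if $R_0\le|y|\le5R_0$.
\item $\nabla\hat r(y)=\int\zeta(y-z)\pi_{b(z)}z\,dz$, and the derivatives of $\hat r$ of order at least two are bounded.
\end{enumerate}
\end{lemma}

Let $L=L(s)\ge1$ be an affine function of time with slope $\epsilon\in[0,1]$. We work on a time interval where $L\gtrsim\ip s^{3/5}$. Let $y$ and $\Pi$ be the $E$-components of $x/L$ and $p-\epsilon x/L$. With $\mathbf D_0=\partial_s+\frac i2[p^2,\cdot\,]$ one has, for smooth $f$,
\begin{equation}\label{DD}
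\mathbf D_0\big(Lf(y)\big)=\epsilon f+\re(\nabla f\cdot\Pi),\qquad
\mathbf D_0^2\big(Lf(y)\big)=L^{-1}\Pi\cdot\nabla^2f\,\Pi-\tfrac14L^{-3}\Delta^2f .
\end{equation}
Our observables are
\[
B_\sigma=\epsilon r(y)+\sigma\re(\nabla r(y)\cdot\Pi),\qquad Q=L^{-1}\Pi\cdot\nabla^2r(y)\,\Pi\ge0 .
\]
Either $\sigma=1$, or else $L=\epsilon(s+t)$ with a fixed $t$, and $\sigma=-s/t$ for $0\le s\le t$. Thus $B_1=\mathbf D_0(Lr)$ and $B_{-s/t}=(Lr-sB_1)/t$. In both cases $\mathbf D_0B_\sigma=\sigma\mathbf D_0B_1$. The forces contribute
\[
\gamma=-\one(|Y_s|\le L)\,\nabla r(y)\cdot\nabla V^a(x+Y_s).
\]
If Assumption~\ref{Rep} holds and $E=X^a$, we put $\Theta=Q+\gamma$ and $\mu=3$. Otherwise we put $\Theta=Q$ and $\mu=2$. Always $\Theta\ge Q$. Finally let
\[
e_\sigma(s)=L^{-\mu}+|\theta'(s)|/L+|\sigma|\sup_x|\nabla w(s,x)| .
\]

\begin{lemma}[Monotonicity]\label{mono}
Let $U$ be an $a$-evolution and $E=X^a$. For the first kind, $E=X$ is also allowed. Let $\ip\cdot$ denote the expectation in $U(s)\Psi$, with $\Psi\in\cS$.
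\begin{enumerate}
\item $\int\ip\Theta\,ds\lesssim\big(1+\int e_1\,ds\big)\|\Psi\|_n^2$.
\item Let $h$ be real with $\hat h\in C_0^\infty$, let $F(z)=\int_{-\infty}^zh^2$, and let $\vartheta>0$. For constants $m\in\R$ and $\lambda\ge L^{\vartheta-1}$, put $A=(B_\sigma-m)/\lambda$. Then, uniformly in $m,\lambda,L$,
\[
\Big|\frac d{ds}\ip{F(A)}-\frac\sigma\lambda\ip{h(A)\Theta h(A)}\Big|\lesssim
\frac{L^{\vartheta-2}}{\lambda^{3}}\Big(\ip Q+\Big(\frac{\epsilon^2}L+\frac1{L^2}\Big)\|\Psi\|_n^2\Big)+\frac{e_\sigma}\lambda\|\Psi\|_n^2 .
\]
\end{enumerate}
\end{lemma}

The main error in part 2 is proportional to the integrable quantity $\ip Q$. This is what will take us below the exponent $2/3$.

\section{Propagation estimates}

Let $\delta_0=3/5$ if Assumption~\ref{Rep} holds, and $\delta_0=2/3$ otherwise. The first estimate says that clusters which are small at times $0$ and $T$ are small in between. The two time intervals may be governed by different evolutions.

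\begin{lemma}[No return]\label{NR}
Let $\delta_0<\delta<\kappa<1$, let $U,U'$ be $a$-evolutions, and let $1\le t\le T$. Let $\Psi,\Xi\in\cS$, with $\Xi$ supported in $|x^a|\le t^{\delta-1}T$. Let $m(x)$ be supported in $|x^a|\ge t^\kappa$, with $|m|+t^\kappa|\nabla m|\lesssim1$. Then
\[
|\ip{U'(t,T)\Xi,\ m\,U(t)\Psi}|\lesssim t^{-\eta}\,\|\Xi\|_n\big(\|\Psi\|_n+\|x\Psi\|\big).
\]
\end{lemma}

\begin{proof}
We may take $t$ large. Apply Lemma~\ref{mono} with
\[
E=X^a,\quad\lambda=\epsilon=t^{\delta-1},\quad L=\epsilon(s+t),\quad v=t^{\kappa-1}/5,\quad A=(B_\sigma-v/2)/\lambda,
\]
with $h\neq0$ even and $\vartheta$ small. By part 1, the time integral of the right side in part 2 is at most $\|\Psi\|_n^2$ times
\[
C\big(t^{3-(5-\vartheta)\delta}+t^{2-(1+\mu)\delta}+t^{1-2\delta}+t^{-\delta}\log t\big)\lesssim t^{-\eta}.
\]
This holds on $[0,t]$ with $\sigma=-s/t$, and on $[t,T]$ with $\sigma=1$. Up to this error, $\ip{F(A)}$ decreases on the first interval and increases on the second.

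At $s=0$ we have $B_0\le|x|/t+C\epsilon$, so $F(A)\lesssim t^{-1}+\one(|x|\ge vt/4)$. At $s=T$ the vector $\Xi$ is supported in $|y|\le1$, where $r$ is constant by Lemma~\ref{graf}(3). So $F(A)\Xi=F(r(0)-v/2\epsilon)\Xi$, and this number is $\lesssim t^{-1}$. Hence, with all observables taken at $s=t$,
\begin{align*}
\|\one(B_{-1}\ge v)U(t)\Psi\|&\lesssim t^{-\eta}(\|\Psi\|_n+\|x\Psi\|),\\
\|\one(B_1\ge v)U'(t,T)\Xi\|&\lesssim t^{-\eta}\|\Xi\|_n .
\end{align*}

Put $B=B_1/v$ and $Z=Lr(y)/vt$. Then $B_{-1}/v=Z-B$, and $Z\ge5$ on $\supp m$. Let $f$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. It remains to show that
\begin{equation}\label{three}
\|f(B)\,m\,f(Z-B)\|\lesssim t^{1-2\kappa}.
\end{equation}
The commutators $[B,Z]$ and $[B,m]$ have norm $\lesssim t^{1-2\kappa}$. Therefore
\[
\big\|f(B)\,m\,e^{i\tau(Z-B)}-f(B)e^{-i\tau B}\,m\,e^{i\tau Z}\big\|\lesssim t^{1-2\kappa}(|\tau|+\tau^2).
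\]
The second operator, as a function of $\tau$, has only frequencies in $[3,\infty)$. So it drops out when we integrate against the Fourier transform of $f_R=f\chi_R$. Since $\int|\hat f_R|(|\tau|+\tau^2)\,d\tau$ stays bounded as $R\to\infty$, \eqref{three} follows.
\end{proof}

We call $\Psi$ \emph{slow} for an $a$-evolution $U$ if $\one(|x^a|\ge\epsilon t)U(t)\Psi\to0$ for every $\epsilon>0$.

\begin{lemma}[Size of slow clusters]\label{size}
If $\Psi$ is slow and $\kappa>\delta_0$, then $\one(|x^a|\ge t^\kappa)U(t)\Psi\to0$.
\end{lemma}

\begin{proof}
Take $\Psi'\in\cS$, $\Xi=\chi_{t^{\delta-1}T}(x^a)U(T)\Psi'$ and $m=1-\chi_{2t^\kappa}(x^a)$. Then $\|\Xi\|_n\lesssim\|\Psi'\|_n$, and for fixed $t$,
\[
\limsup_{T\to\infty}\|\Xi-U(T)\Psi\|\le\|\Psi-\Psi'\| .
\]
Lemma~\ref{NR} gives $\limsup_t\ip{U(t)\Psi,mU(t)\Psi}\le(\|\Psi\|+\|\Psi'\|)\|\Psi-\Psi'\|$. Now let $\Psi'\to\Psi$, and recall that $\kappa>\delta_0$ is arbitrary.
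\end{proof}

\begin{lemma}[Sojourn time]\label{soj}
Let Assumption~\ref{Rep} hold and let the $X^i$ span $X$. For $\Psi\in\cD$, $R\ge1$ and $T\ge R^{31/20}$,
\[
\frac1T\int_0^T\|\one(R\le|x|\le2R)e^{-itH}\Psi\|^2dt\lesssim R^{-1/20}\|\Psi\|_n^2 .
\]
\end{lemma}

\begin{proof}
By time translation and density we may take $T=R^{31/20}$, $R$ large, and $\Psi\in\cS$ with $\|\Psi\|_n=1$. Apply Lemma~\ref{mono} to $\Psi(s)=U_0(s)\Psi$ with $\epsilon=0$, $L=R/2R_0$, $\vartheta=1/4$ and $B=B_1$. It gives
\begin{equation}\label{loc}
\int_0^T\ip{h(B/\lambda)\,\Theta\,h(B/\lambda)}\,ds\lesssim\lambda\qquad\text{for all }\lambda\ge\lambda_0:=L^{-1/2}.
\end{equation}
Let $J=\one(R_0\le|y|\le5R_0)\one(|Y_s|\le L)$. Lemma~\ref{graf}(4,5) gives $J\lesssim L^2\Theta$ and $BJB\lesssim L\Theta$. Choose $h$ with $h(0)=1$. Then
\[
1=h(B/\lambda_0)-\int_{\lambda_0}^\infty B\,h'(B/\lambda)\,\lambda^{-2}d\lambda .
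\]
We use \eqref{loc} for $h$ and for $h'$. Minkowski's inequality yields
\[
\Big(\int_0^T\|J\Psi(s)\|^2ds\Big)^{1/2}\lesssim L\lambda_0^{1/2}+\int_{\lambda_0}^\infty(L\lambda)^{1/2}\lambda^{-2}d\lambda\lesssim L^{3/4}.
\]
Since $\one(R\le|x+Y_s|\le2R)\le J+\one(|Y_s|>L)$, this and \eqref{Y} prove \eqref{key2}, and hence the lemma.
\end{proof}

\section{Proof of the main result}

\subsection{Slow states and Rayleigh states}

Define the closed, invariant subspace
\[
\HH^a_\slow=\{\Psi\in\HH^a:\ \one(|x^a|\ge\epsilon t)e^{-itH^a}\Psi\to0\text{ for all }\epsilon>0\}.
\]
By \eqref{Y} these are the slow vectors of $U_0^a$.

The asymptotic Weyl operators
\[
\cW_+(k)=\text{s-}\lim_{t\to\infty}e^{itH^a}\cW(e^{-it\omega}k)e^{-itH^a}
\]
exist. Indeed, for $k\in C_0^\infty((0,\infty);\fk)$ the time derivative is $\cO(t^{-2})$, because $\ip{g\,q\xi,e^{-it\omega}k}$ decays rapidly. On an eigenvector the limit extends to all $k\in\fh$, since $\cW(e^{-it\omega}k)\Psi_E$ is continuous in $k$, uniformly in $t$. We use $\cW_+(k)$ only in these two cases. As $t\to\infty$, $\cW(e^{-it\omega}k)$ tends weakly to $e^{-\|k\|^2/2}$. It follows that
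\[
W^a\big(\Psi_E\otimes\cW(k)\Omega\big)=\cW_+(k)\Psi_E
\]
defines an isometry $W^a:\HH^a_{\rm pp}\otimes\FF\to\HH^a$. Its range is invariant under $e^{-itH^a}$. It lies in $\HH^a_\slow$, because Weyl operators commute with $x$.

\subsection{Reduction to two propositions}

\begin{proposition}[Asymptotic clustering]\label{clus}
Under Assumption~\ref{C} alone, the limits
\[
Z_a\Psi=\lim_{t\to\infty}e^{itH}\,\cW(u_t\,qp_a)\,e^{-iS_a(t,p_a)}e^{-itH^a}\Psi,\qquad\Psi\in L^2(X_a)\otimes\HH^a_\slow,
\]
exist, and $\HH=\bigoplus_a\Ran Z_a$.
\end{proposition}

\begin{proposition}[Slow states]\label{slowp}
Under Assumption~\ref{Rep} or Assumption~\ref{IR}, $\Ran W^a=\HH^a_\slow$ for every $a$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
By the definition of $W^a$,
\[
e^{-itE}\cW(e^{-it\omega}k)\Psi_E-e^{-itH^a}W^a\big(\Psi_E\otimes\cW(k)\Omega\big)\to0 .
\]
So $W_+$ exists and equals $Z_a(1\otimes W^a)$ on the summand $a$. Each $Z_a$ is isometric, and the two propositions show that $W_+$ is unitary.
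\end{proof}

\section{Asymptotic clustering}

In this section we prove Proposition~\ref{clus}. Call a real function $J\in C_0^\infty(X)$ \emph{flat} if there is $d>0$ such that, for each $i$, $\pi^i\nabla J(x)=0$ when $|x^i|\le d$. Flat functions form an algebra. Let $\xi\in X_a^\circ$, and let $r$ be Graf's function on $X^a$. For small $\epsilon$,
\begin{equation}\label{bump}
J(x)=\chi_\epsilon(x_a-\xi)\,\chi_1\big(r(x^a/\epsilon)-r(0)\big)
\end{equation}
is flat, equals $1$ near $\xi$, and is supported within distance $C\epsilon$ of $\xi$. So flat functions are dense in the real space $C_0(X)$.

\begin{lemma}\label{DS}
Let $J$ be flat. Let $U,U'$ be evolutions of the first kind, possibly with different $a$. Suppose that for $t\ge1$ their potentials $V^a+w$ agree when $x/t$ is in a fixed neighbourhood of $\supp J$. Then $U'(t)^*J(x/t)U(t)$ converges strongly.
\end{lemma}

\begin{proof}
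Let $\Pi=p-x/t$ and $B_J=J(x/t)+\re(\nabla J(x/t)\cdot\Pi)$. By flatness and \eqref{Y}, $\nabla J(x/t)\cdot\nabla V_i(x+Y_t)=\cO(t^{-2})$. So \eqref{gen} and \eqref{DD} give, on $\cS$,
\begin{align*}
\tfrac d{dt}\,U'^*\,tJ(x/t)\,U&=U'^*\big(B_J+\cO(t^{-2})\big)U,\\
\tfrac d{dt}\,U'^*B_JU&=U'^*\big(t^{-1}\Pi\cdot\nabla^2J(x/t)\,\Pi+\cO(t^{-2})\big)U .
\end{align*}
Use Lemma~\ref{mono} with $E=X$ and $L=\epsilon t$, where $\epsilon R_0<d$. If $|z-y|\le1$ and $i\le b(z)$, then $|\epsilon y^i|<d$. Hence $\pm\nabla^2J(\epsilon y)\lesssim\pi_{b(z)}$. By Lemma~\ref{graf}(4), $\pm t^{-1}\Pi\cdot\nabla^2J\,\Pi\lesssim Q$.

By Lemma~\ref{mono}(1) and the Cauchy--Schwarz inequality, $\ip{\Xi,U'^*B_JU\Psi}$ converges for $\Psi\in\cS$, uniformly in $\|\Xi\|_n\le1$. Since $B_J=\cO(1)$, \eqref{int} shows that $U'^*B_JU\Psi$ converges in norm. Up to a vanishing error, $U'^*J(x/t)U\Psi$ is its Ces\`aro mean.
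\end{proof}

Take $U=U'=U_0$. The limits define a representation of $C_0(X)$, which is non-degenerate because $\|xU_0(t)\Psi\|\lesssim t$ on $\cS$. So there is a commuting self-adjoint family $P^+$, the asymptotic velocity, with
\[
f(P^+)=\text{s-}\lim U_0(t)^*f(x/t)U_0(t),\qquad f\in C_0(X).
\]
We show that $Z_a$ exists and has range $\Ran\one(P^+\in X_a^\circ)$. This proves the proposition.

Fix $\xi\in X_a^\circ$ and $J$ as in \eqref{bump}. Let $\mathcal C$ be a closed ball in $X_a$ around $\xi$ on which $J=1$. Let $\tilde J\in C_0^\infty$ be equal to $1$ near $\supp J$, and supported where $x^i\ne0$ for all $i\not\le a$. Put $w(t,x)=\tilde J(x/t)I_a(x)$ for $t\ge1$, and $w(t,x)=w(1,x)$ for $0\le t\le1$. Let $U_1$ and $U_2$ be the corresponding $a$-evolutions of the first and second kind. For $l=0,1,2$ let
\[
\mathscr M_l=\{\Psi:\ \one(\operatorname{dist}(x/t,\mathcal C)\ge\epsilon)U_l(t)\Psi\to0\text{ for all }\epsilon>0\}.
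\]
Then $\mathscr M_0=\Ran\one(P^+\in\mathcal C)$. By Lemma~\ref{DS}, used in both directions, $U_0^*U_1$ converges on $\mathscr M_1$ to a unitary map onto $\mathscr M_0$.

Differentiating $U_l^*(x_a-tp_a)U_l$ gives
\begin{equation}\label{log}
\|(x_a-tp_a)U_l(t)\Psi\|\le C_\Psi\log(2+t),\qquad\Psi\in\cS,\ l=1,2 .
\end{equation}
For $f$ in a bounded subset of $C_0^\infty(X_a)$, Fourier inversion gives
\begin{equation}\label{xp}
\|(f(x_a/t)-f(p_a))\Xi\|\lesssim\|(x_a/t-p_a)\Xi\|+t^{-1}\|\Xi\| .
\end{equation}
Hence $\mathscr M_2=\one(p_a\in\mathcal C)L^2(X_a)\otimes\HH^a_\slow$.

\begin{lemma}\label{Dol}
Let $(U,U')$ be $(U_1,U_2)$ or $(U_2,U_1)$. If $\Psi$ is slow for $U$, then $U'(t)^*U(t)\Psi$ converges.
\end{lemma}

\begin{proof}
Fix $\delta_0<\delta<\kappa<1$ and $\Psi'\in\cS$. Up to $\cO(s^{-2})$ and a sign, the difference of the generators at time $s$ is
\[
\big[w(s,x+Y_s)-w(s,x)\big]+\big[w(s,x_a)-w(s,sp_a)\big]+\big[w(s,x)-w(s,x_a)\big].
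\]
Applied to $U(s)\Psi'$, the first bracket has norm $\lesssim s^{-3/2}$. So does the second, by \eqref{log} and \eqref{xp}. The third, multiplied by $\chi_{2s^\kappa}(x^a)$, is $\lesssim s^{\kappa-2}$. The rest of it is $s^{-1}m$, with $m$ as in Lemma~\ref{NR} at time $s$.

The vector $\Xi=\chi_{T^\delta}(x^a)U(T)\Psi'$ satisfies the support condition of that lemma for all $s\le T$. With $O_t=U'(t)^*U(t)$, integration over $[t,T]$ gives
\[
|\ip{U'(T)^*\Xi,(O_T-O_t)\Psi'}|\le C_{\Psi'}t^{-\eta}.
\]
By Lemma~\ref{size}, $\limsup_T\|U'(T)^*\Xi-O_T\Psi\|\le\|\Psi-\Psi'\|$. Since $\Psi'$ can be taken arbitrarily close to $\Psi$,
\[
\|(O_T-O_t)\Psi\|^2=2\re\ip{O_T\Psi,(O_T-O_t)\Psi}\to0\qquad(T\ge t\to\infty).\qedhere
\]
\end{proof}

Vectors in $\mathscr M_1$ and $\mathscr M_2$ are slow. So $U_0^*U_2$ converges on $\mathscr M_2$ to a unitary map onto $\mathscr M_0$. For $p_a\in\mathcal C$ and $s\ge1$ we have $w(s,sp_a)=I_a(sp_a)$. Also $G_t\,\cW(u_t\,qp^a)^*=\cW(u_t\,qp_a)$. The limit is therefore $Z_a$, up to a fixed unitary function of $p_a$. Countably many balls $\mathcal C$ cover $X_a^\circ$, which has full measure in $X_a$. This proves Proposition~\ref{clus}.\qed

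\section{Slow states without infrared cutoff}\label{sec7}

In this section we prove Proposition~\ref{slowp} under Assumption~\ref{Rep}. We drop the index $a$, so the $X^i$ span $X$ and $W=W^a$. Field modes orthogonal to $\Ran q$ are free, and they factor out of both $\HH_\slow$ and $\Ran W$. We may therefore assume $\dim\fk<\infty$.

We write $\Psi_t=e^{-itH}\Psi$ and $p(t)=e^{itH}pe^{-itH}$, and $\Psi_E$ denotes a normalized eigenvector. For a bounded family of vectors $\Xi_T$ define the seminorm
\[
\mn{\Xi_T}^2=\limsup_{T\to\infty}\frac1T\int_0^T\|\Xi_t\|^2dt .
\]
Let $\cD_0\subset\cS$ be the dense space spanned by the vectors $f\otimes a^*(k_1)\cdots a^*(k_l)\Omega$ with $f\in C_0^\infty(X)$ and $k_j\in C_0^\infty((0,\infty);\fk)$. Constants may now depend on the vectors considered.

\subsection{Localization of the particles}

Sum Lemma~\ref{soj} over the dyadic shells between $R$ and $T^{0.62}$. This is allowed since $0.62\cdot31/20<1$. For larger $|x|$ use Lemma~\ref{size} and \eqref{Y}. Approximating by vectors in $\cD$ in the first step, we obtain
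\begin{equation}\label{tight}
\lim_{R\to\infty}\mn{\one(|x|\ge R)\Psi_T}=0\qquad\text{for }\Psi\in\HH_\slow .
\end{equation}
Next we bound the displacement $D(S)=\int_0^Sp(\tau)\,d\tau$.

\begin{lemma}\label{disp}
Let $\chi\in C_0^\infty(X)$ be real, $\Psi\in\cD_0$ and $S\ge1$. The quantities
\[
\|D(\pm S)\Psi_E\|_n,\qquad\mn{\chi D(S)\Psi_T},\qquad\sup_{T\ge S}\|\chi D(-S)\Psi_T\|
\]
are all $\lesssim S^{1-\eta}$.
\end{lemma}

\begin{proof}
By \eqref{gen},
\begin{equation}\label{Dx}
D(S)=U_0(S)^*xU_0(S)-x+\cO(1)=e^{iSH}xe^{-iSH}-x+\cO(S^{1/2}).
\end{equation}
The operator $v_R=i[H,(1-\chi_R)x]$ is $\cO(1)$ uniformly in $R\ge1$, and is supported in $|x|\ge R/2$. Hence
\begin{equation}\label{vR}
\|v_R\Xi\|^2\lesssim\|\one(|x|\ge R/2)\Xi\|\,\|\Xi\|_n .
\end{equation}
For $R=S^{1/2}$, \eqref{Dx} gives $D(S)=\int_0^Se^{i\tau H}v_Re^{-i\tau H}d\tau+\cO(S^{1/2})$.

Lemma~\ref{soj} implies $\|\one(|x|\ge R)\Psi_E\|^2\lesssim R^{-1/20}$. This proves the first bound for $n=0$. It follows for all $n$, because $(H-E)D(\pm S)\Psi_E$ is bounded in every norm.

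For the second bound, split $v_R=(v_R-v_{S^2})+v_{S^2}$. The first part is supported in $R/2\le|x|\le S^2$. It is estimated as in \eqref{vR}, using Lemma~\ref{soj}. For the second part note that
\[
\|\one(|x|\ge S^2/2)e^{-i\tau H}\chi\Xi\|\lesssim S^{-1}\|\Xi\|_n\qquad(0\le\tau\le S).
\]
By \eqref{int} this gives $\|\chi e^{i\tau H}v_{S^2}\Psi_{T+\tau}\|\lesssim S^{-1/2}$.

For the third bound we may, by Remark~\ref{rev}, estimate $\chi D(S)\Psi_{-T}$ instead. Since $\Psi$ has compact support in $x$, \eqref{Y} shows that $U_0(T)\Psi_{-T}=G_T^*\Psi$ differs from $\Xi'=\chi_{T^\delta}G_T^*\Psi$ by at most $CT^{-1}$ in norm. By \eqref{Dx}, for $\Xi\in\cD$,
\[
|\ip{\chi\Xi,D(S)\Psi_{-T}}|\le|\ip{x\,U_0(S)\chi\Xi,\ U_0(S,T)\Xi'}|+C\|\Xi\|_n .
\]
Write
\[
x=x\chi_{2S^\kappa}+x(\chi_{S^{1+\vartheta}}-\chi_{2S^\kappa})+x(1-\chi_{S^{1+\vartheta}}).
\]
The three terms contribute at most $C\|\Xi\|_n$ times $S^\kappa$, $S^{1+\vartheta-\eta}$ and $1$. For the second we use Lemma~\ref{NR}, and for the third the moment bounds of Lemma~\ref{en}. Choose $\vartheta=\eta/2$ and apply \eqref{int}.
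\end{proof}

\subsection{Localization of the photons}

Embed $\fh$ in $\fh_\ex=L^2(\R,d\omega;\fk)$, and let $\HH_\ex\supset\HH$ be the corresponding Hilbert space. The modes with $\omega<0$ evolve freely, and vectors of $\HH$ have no photons in them. The extended Hamiltonian $H_\ex$ has the same eigenvectors as $H$.

We pass to the variable $s$ by $f(s)=(2\pi)^{-1/2}\int e^{i\omega s}f(\omega)\,d\omega$. Free photons then move to the right with unit speed. The function $\one(\omega>0)g(\omega)$ becomes a function $g(s)$ with
\[
|g^{(k)}(s)|\lesssim\ip s^{-3/2-k},\qquad\int g(s)\,ds=0 .
\]
The Heisenberg equation for the annihilation operators gives
\begin{equation}\label{pull}
e^{iTH}a(s)\Psi_T=a(s-T)\Psi+i\int_0^Tg(s-T+t)\,qp(t)\Psi\,dt .
\end{equation}
This holds for $\Psi\in\cD$ after smearing with a function in $C_0^\infty(\R\setminus\{0\})$ in the variable $\omega$. By continuity it holds without smearing if $\NF^{1/2}\Psi\in\cD$. In that case put
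\[
\Psi^{\rm out}(s)=a(s)\Psi+i\int_0^\infty g(s+t)\,qp(t)\Psi\,dt=\lim_{T\to\infty}e^{iTH}a(s+T)\Psi_T .
\]
Then \eqref{pull} becomes
\begin{equation}\label{pull2}
a(s)\Psi_T=e^{-iTH}\Psi^{\rm out}(s-T)-i\int_0^\infty g(s+\tau)\,qp(\tau)\Psi_T\,d\tau .
\end{equation}
For $\Psi\in\cD_0$, \eqref{pull} and $d\Gamma(\omega^2)\le\HF^2$ give, uniformly in $T$,
\begin{equation}\label{H1}
\sup_s\|a(s)\Psi_T\|+\int\|\partial_sa(s)\Psi_T\|^2ds\lesssim1 .
\end{equation}

\begin{lemma}\label{dens}
Let $\chi\in C_0^\infty(X)$ be real and $\Psi\in\cD_0$.
\begin{enumerate}
\item For $s\le0$ and $T\ge0$, $\|\chi a(s)\Psi_T\|\lesssim\|a(s-T)\Psi\|+\ip s^{-1/2-\eta}$.
\item For $s\ge0$, $\mn{\chi a(s)\Psi_T}\lesssim\ip s^{-1/2-\eta}$.
\item $\NF^{1/2}\Psi_E\in\cD$, and $\|a(s)\Psi_E\|_n\lesssim\ip s^{-1/2-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. In \eqref{pull} substitute $\tau=T-t$ and integrate by parts. By Lemma~\ref{disp}, the integral contributes to $\chi a(s)\Psi_T$ at most a constant times
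\[
\ip{|s|+T}^{-3/2}T^{1-\eta}+\int_0^T\ip{|s|+\tau}^{-5/2}\tau^{1-\eta}d\tau\lesssim\ip s^{-1/2-\eta}.
\]

2. The integral in \eqref{pull2} is estimated in the same way. It remains to show that $\Psi^{\rm out}(s)\to0$ as $s\to-\infty$. By \eqref{H1} and Fatou's lemma, $\partial_s\Psi^{\rm out}$ is square integrable. So for fixed $S$, the difference between $\Psi^{\rm out}(s)$ and its mean over $[s,s+S]$ tends to zero. This mean has norm at most $o(1)+CS^{-1}\|g*\one_{[0,S]}\|_1$. The last expression tends to zero as $S\to\infty$, because $\int g=0$.

3. Let $T\to\pm\infty$ in the smeared form of \eqref{pull}. The free term tends to zero, since $a(e^{iT\omega}f)(1+\HF)^{-1/2}\to0$ strongly. Thus $a(f)\Psi_E=\int\bar f\,\Xi_\pm\,ds$, where
\[
\Xi_\pm(s)=i\int_0^{\pm\infty}g(s-\tau)\,qp(-\tau)\Psi_E\,d\tau .
\]
The bounded function $\Xi_+-\Xi_-$ has Fourier transform supported at $0$, so it is constant. It is the convolution of $g$ with a bounded function, so its means over long intervals tend to zero. Hence $\Xi_+=\Xi_-$. Integration by parts gives the stated bound for $\Xi_+$ if $s\le0$, and for $\Xi_-$ if $s\ge0$. So $\Xi_+$ is square integrable and equals $a(\cdot)\Psi_E$.
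\end{proof}

\subsection{Decoupling of the outgoing photons}

Factor $\HH_\ex=\HH_{<R}\otimes\FF_{>R}$, where the first factor contains the particles and the photons with $s<R$. Let $\Gamma_R=\Gamma(\one_{s<R})$, regarded as a map onto $\HH_{<R}$. Define the partial scalar product $K_R(\Xi,\Psi)\in\FF_{>R}$ by
\[
\ip{\xi,K_R(\Xi,\Psi)}=\ip{\Gamma_R\Xi\otimes\xi,\Psi},\qquad\xi\in\FF_{>R}.
\]
For an orthonormal basis $(\Xi_k)$ we have $\sum_k\|K_R(\Xi_k,\Psi)\|^2=\|\Psi\|^2$.

\begin{lemma}\label{dec}
Let $\Psi\in\cD_0$. The following hold uniformly in $T\ge0$ and $R\ge1$.
\begin{enumerate}
\item For $\Xi$ in a dense set, $\big|\,\|K_{R+1}(e^{-iH_\ex}\Xi,\Psi_{T+1})\|-\|K_R(\Xi,\Psi_T)\|\,\big|\lesssim R^{-1}$.
\item $\|K_R(\Psi_E,\Psi_T)\|\le\|W^*\Psi\|+CR^{-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the interaction picture of the free field, with $t=0$ corresponding to time $T$. The generator is
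\[
H_I(t)=H_{\rm p}-\sum_jp_j\Phi(g_j^t),\qquad g_j^t=g(\cdot+t)\,q\mathbf e_j,
\]
where $(\mathbf e_j)$ is an orthonormal basis of $X$ and $H_{\rm p}$ acts on the particles only. Put
\[
\Phi_j(t)=\Phi(\one_{s>R}\,g_j^t),\qquad a_j(t)=a(\one_{s>R}\,g_j^t),\qquad R_t=R+t .
\]
Since $q$ is real, $\Phi_j(t)$ commutes with $H_I(t)$.

Let $\Xi(t)$ be a solution in this picture, and let $\Psi'(t)$ satisfy $(\partial_t+iH_I)\Psi'=\Upsilon$. The part of $H_I$ that acts on $\HH_{<R}$ commutes with $\Gamma_R$ and cancels in the derivative of $K_R$. Also $\Gamma_R\Phi_j=\Gamma_Ra_j$. Hence
\begin{equation}\label{dK}
\frac d{dt}K_R(\Xi,\Psi')=i\sum_j\Big(K_R(p_j\Xi,\Phi_j\Psi')-K_R(p_ja_j\Xi,\Psi')\Big)+K_R(\Xi,\Upsilon).
\end{equation}

\emph{Bounds on the tail fields.} Let $[f]=\|f\|_2+\int|\ip{f,g(\cdot-\tau)}|\,d\tau$. By \eqref{pull}, $\|a(f)\Xi_t\|_n\lesssim[f]$ uniformly in $t\in\R$, if $\Xi\in\cD$ and $\NF^{1/2}\Xi\in\cD$. Since $a(f)$ commutes with $p$, a second use of \eqref{pull} gives $\|a(f)a(f')\Psi_t\|\lesssim[f][f']$. By the commutation relations, the same bounds hold for $\|\Phi(f)\Psi_t\|$ and $\|\Phi(f)\Phi(f')\Psi_t\|$. As $\int g=0$,
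\[
\int|\ip{f,g(\cdot-\tau)}|\,d\tau\le\int|g(s)|\min\big(2\|f\|_1,|s|\operatorname{Var}f\big)\,ds\lesssim\big(\|f\|_1\operatorname{Var}f\big)^{1/2},
\]
where $\operatorname{Var}$ is the total variation. So $[\one_{s>R}\,g]\lesssim R^{-1}$ and $[\one_{s>R}\,g']\lesssim R^{-2}$.

Let $\Psi(t)$ be the solution with $\Psi(0)=\Psi_T$. We have shown that
\begin{equation}\label{tail}
\|\Phi_j\Psi(t)\|\lesssim R_t^{-1},\qquad\|\Phi_j\Phi_k\Psi(t)\|+\|\dot\Phi_j\Psi(t)\|\lesssim R_t^{-2}.
\end{equation}

\emph{Part 1.} Take $\Xi$ in the algebraic tensor product of $\cD_0$ with the finite-particle vectors of the negative modes, and integrate \eqref{dK} over $[0,1]$. Undoing the interaction picture at time $1$ moves the cut from $R$ to $R+1$.

\emph{Part 2.} Let $\Xi(t)$ be the solution with $\Xi(0)=\Psi_E$, and let $k(t)=K_R(\Xi(t),\Psi(t))$. By Lemma~\ref{dens}(3), $\|p_ja_j\Xi(t)\|\lesssim R_t^{-1-\eta}$. The other term in \eqref{dK} is only of size $R_t^{-1}$, so we average it over an interval $[t_0,t_0+\ell]$ with $\ell=R_{t_0}^{1/2}$.

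For $t$ in this interval, let $\Xi^{j,t}$ be the solution which equals $p_j\Xi(t)$ at time $t$. Apply \eqref{dK} to $\Xi^{j,t}$ and $\Psi'=\Phi_j\Psi$, for which $\Upsilon=\dot\Phi_j\Psi$. By the bounds above, all terms are $\lesssim R_{t_0}^{-2}$. Hence
\[
\big\|K_R\big(p_j\Xi(t),\Phi_j\Psi(t)\big)-K_R\big(\Xi^{j,t}(t_0),\Phi_j\Psi(t_0)\big)\big\|\lesssim\ell R_{t_0}^{-2}.
\]
Moreover $\|\int_{t_0}^{t_0+\ell}\Xi^{j,t}(t_0)\,dt\|=\|D_j(\ell)\Psi_E\|\lesssim\ell^{1-\eta}$, by Lemma~\ref{disp}. Altogether
\[
\|k(t_0+\ell)-k(t_0)\|\lesssim\ell\,R_{t_0}^{-1-\eta}.
\]
Summing over consecutive intervals gives $\|k(t_l)-k(0)\|\lesssim R^{-\eta}$ along a sequence $t_l\to\infty$.

Finally we find the weak limit of $k(t)$. We have $(1-\Gamma_R)\Xi(t)\to0$. So for $f$ supported in $s>R$,
\[
\lim_{t\to\infty}\ip{\cW(f)\Omega,k(t)}=\lim_{t\to\infty}\ip{\cW(f)\Xi(t),\Psi(t)}=\ip{W(\Psi_E\otimes P\,\cW(f)\Omega),\Psi_T},
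\]
where $P$ projects onto $\FF$. Coherent vectors are total, so the weak limit exists and has norm at most $\|W^*\Psi_T\|=\|W^*\Psi\|$. It lies within $CR^{-\eta}$ of $k(0)$.
\end{proof}

\subsection{Proof of Proposition~\ref{slowp} for repulsive tails}\label{cpt}

Suppose that $\Psi\in\HH_\slow$ is a unit vector with $W^*\Psi=0$. Let $\mathbf M_T$ be a limit of Ces\`aro means along an ultrafilter at $T=\infty$, and let $\mathbf L_R$ be a Banach limit over $R\in\mathbb N$. The formula
\[
\ip{\Xi,\Sigma\,\Xi}=\mathbf L_R\,\mathbf M_T\,\|K_R(\Xi,\Psi_T)\|^2
\]
defines a positive operator on $\HH_\ex$ with trace at most $1$.

Approximate $\Psi$ by vectors in $\cD_0$. Lemma~\ref{dec}(1) shows that $\Sigma$ commutes with $e^{-iH_\ex}$. Being compact, $\Sigma$ is then supported on the closed span of the eigenvectors of $H_\ex$. By Lemma~\ref{dec}(2), it vanishes on these. So $\Sigma=0$.

We now show that $\Sigma\ne0$. By \eqref{tight} there is $\chi=\chi_{R_1}$ with $\mathbf M_T\|\chi\Psi_T\|^2\ge3/4$. Choose a unit vector $\Psi'\in\cD_0$ with $\|\Psi-\Psi'\|\le1/20$. By Lemma~\ref{dens}(1,2), \eqref{H1} and Fatou's lemma, for all $R>S\ge1$,
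\[
\mathbf M_T\int_{(-\infty,-S)\cup(S,R)}\|a(s)\chi\Psi'_T\|^2ds\lesssim S^{-\eta}.
\]
Fix $S$ so that the left side is at most $1/8$.

On $L^2(X)\otimes\Gamma(L^2([-S,S];\fk))$ consider $p^2+x^2+d\Gamma(1-\partial_s^2)$, with Neumann boundary conditions. This operator has compact resolvent. By \eqref{H1}, its expectation in $\chi\Psi'_T$ is bounded uniformly in $T$. So one of its finite-rank spectral projections captures all but $1/8$ of $\|\chi\Psi'_T\|^2$.

Let $\Xi_1,\dots,\Xi_l$ be an orthonormal basis of the range of this projection, tensored with the vacuum outside $[-S,S]$. Then, for every $R>S$,
\[
\sum_k\mathbf M_T\|K_R(\chi\Xi_k,\Psi'_T)\|^2\ge\mathbf M_T\|\chi\Psi'_T\|^2-\tfrac14 .
\]
Replacing $\Psi'$ by $\Psi$ changes each side by at most $1/10$. Hence $\sum_k\ip{\chi\Xi_k,\Sigma\chi\Xi_k}\ge3/10$, a contradiction.\qed

\section{Slow states with an infrared cutoff}

In this section we prove Proposition~\ref{slowp} under Assumption~\ref{IR}. We keep the conventions of Section~\ref{sec7}. The identities \eqref{pull} and \eqref{pull2} did not use repulsion, and $g(s)$ is now a Schwartz function. We also discard the free modes with $\omega<\omega_0$, so that $\NF\le\HF/\omega_0$. Suppose that $\mathscr K=\HH_\slow\ominus\Ran W$ is not zero.

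\subsubsection*{A state without outgoing photons}

The space $\mathscr K$ is invariant under $e^{-itH}$ and under the $\cW_+(k)$. So the asymptotic annihilation operators $a_+(k)$, which are linear combinations of their generators, map $\mathscr K\cap\cD$ into $\mathscr K$. They lower the energy by at least $\omega_0$, because $e^{itH}a_+(k)e^{-itH}=a_+(e^{it\omega}k)$.

Choose a unit vector $\Psi\in\mathscr K$ with energy below $\inf\operatorname{spec}(H|_{\mathscr K})+\omega_0/2$. It is annihilated by all $a_+(k)$, which means $\Psi^{\rm out}=0$. By \eqref{pull} for $s<0$ and \eqref{pull2} for $s>0$,
\begin{equation}\label{vac}
\|a(s)\Psi_T\|\lesssim\one(s<0)\|a(s-T)\Psi\|+\ip s^{-2}.
\end{equation}

Now $u=\omega^{-1/2}\rho$ is square integrable. Conjugation with $\cW(u\,qp)$ turns $H$ into
\[
\tfrac12p^2+\HF+V(x+Y),\qquad\xi\cdot Y=\Phi(iu\,q\xi)=\cO(1),
\]
and similarly for each $H^a$. We work in this representation. It preserves slowness, and it preserves \eqref{vac} because $u(s)$ is a Schwartz function. As in Section~\ref{cpt}, for each $\epsilon>0$ there is a finite-rank operator $P_\epsilon$ on the Fock space with
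\begin{equation}\label{ft}
\sup_{T\ge0}\|(1-P_\epsilon)\Psi_T\|\le\epsilon .
\end{equation}

\subsubsection*{A virial estimate}

Let $y=x/L$ with constant $L\ge1$, and let $A_L=L\re(\nabla\hat r(y)\cdot p)$. Then
\[
i[H,A_L]=p\cdot\nabla^2\hat r(y)\,p-\tfrac14L^{-2}\Delta^2\hat r(y)-L\nabla\hat r(y)\cdot\nabla V(x+Y).
\]
By Lemma~\ref{graf}(1,6), $|\pi^i\nabla\hat r(y)|\lesssim|y^i|\one(|y^i|\ge3)$. So the last term is bounded by $C/L+C|Y|\one(|Y|>L)$.

For $\Psi'\in\cS$, the moment bounds and $i[H,x]=\cO(1)$ give
\[
\lim_{T\to\infty}\|x\Psi'_T\|/T=\|P^+\Psi'\|\lesssim\|\Psi'\|_n .
\]
Since $\Psi$ is slow, $P^+\Psi=0$. So the limit is $\lesssim\|\Psi'-\Psi\|_n$, and it controls $\ip{\Psi'_T,A_L\Psi'_T}/T$. Average the commutator identity in the state $\Psi'_T$, and let $\Psi'\to\Psi$ in $\cD$. This yields
\begin{equation}\label{vir}
\mn{(\nabla^2\hat r(x/L))^{1/2}p\,\Psi_T}^2\lesssim1/L .
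\end{equation}

Choose $a$ maximal such that $\mn{\one(|x^a|\le R)\Psi_T}>0$ for some $R$. Such an $a$ exists, since $X^a=\{0\}$ has this property. By maximality,
\[
\mn{\one(|x^a|\le R,\ |x^i|\le R')\Psi_T}=0\qquad\text{for all }i\not\le a\text{ and all }R,R' .
\]
By interpolation as in \eqref{vR}, the same holds for $p\Psi_T$.

Suppose that $|x^a|\le R\le L$, and that $|x^i|\ge2R_0L$ for all $i\not\le a$. Then $b(z)=a$ whenever $|z-y|\le2$, by Lemma~\ref{graf}(1). Hence $\nabla^2\hat r(y)=\pi_a$. Letting $L\to\infty$ in \eqref{vir}, we get $\mn{\one(|x^a|\le R)p_a\Psi_T}=0$. Interpolating once more,
\begin{equation}\label{rest}
\mn{\one(|x^a|\le R)\big(\tfrac12p_a^2+I_a(x+Y)\big)\Psi_T}=0\qquad\text{for all }R .
\end{equation}

\subsubsection*{Conclusion}

For $\Xi\in\HH^a$ let $f_T(\Xi)\in L^2(X_a)$ be the partial scalar product of $\Xi$ with $\Psi_T$. Since $H-H^a=\frac12p_a^2+I_a(x+Y)$, Duhamel's formula and \eqref{rest} give
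\begin{equation}\label{stat}
\mn{f_{T+t}(e^{-itH^a}\Xi)-f_T(\Xi)}=0\qquad\text{for every }t .
\end{equation}
Choose $R$ and $\mathbf M_T$ so that $\mathbf M_T\|\one(|x^a|\le R)\Psi_T\|^2>0$. The form $\mathbf M_T\|f_T(\Xi)\|^2$ defines a positive trace class operator on $\HH^a$. It is non-zero, by \eqref{ft} and the compactness of $\chi_{2R}(x^a)\ip{p^a}^{-1}$. By \eqref{stat} it commutes with $e^{-itH^a}$.

So there is a unit vector $\Xi$ with $H^a\Xi=E\Xi$ and $\mn{f_T(\Xi)}>0$. Averaging \eqref{stat} over $t\in[0,\tau]$ gives
\[
0<\mn{f_T(\Xi)}\le\Big\|\frac1\tau\int_0^\tau e^{it(E-H)}\Psi\,dt\Big\|\longrightarrow\|\one(H=E)\Psi\|\qquad(\tau\to\infty).
\]
But $\Psi$ is orthogonal to $\Ran W$, which contains all eigenvectors of $H$. This contradiction completes the proof of Proposition~\ref{slowp}.\qed

\appendix
\section{Commutator estimates}

\subsubsection*{Proof of Lemma~\ref{graf}}

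Let $\nu_b=M^{2\dim X^b}$ with $M$ large, and put
\[
r_0(z)=\max_b\big(|\pi_bz|^2+\nu_b\big)^{1/2},\quad r=r_0*\zeta,\quad\hat r=\tfrac12r_0^2*\zeta,\quad R_0=2+\max_b\sqrt{\nu_b}.
\]
Let $b=b(z)$ be a maximizer. It is unique and locally constant off a closed null set. The function $r_0$ is convex and Lipschitz, with $\nabla r_0=\pi_bz/r_0$.

Comparison with $X^b=\{0\}$ gives $|z^b|^2\le\nu_b$. If $i\not\le b$, comparison with $X^{b'}=X^b+X^i$ gives $|z^{b'}|^2\ge(M^2-1)\nu_b$. Since $|z^{b'}|\lesssim|z^b|+|z^i|$, we get
\begin{equation}\label{sep}
|z^i|\ge M'\sqrt{\nu_b}\qquad(i\not\le b),
\end{equation}
where $M'\to\infty$ as $M\to\infty$. This proves (1) and (3). Part (6) holds because $r_0^2-|z|^2$ is bounded.

The Hessian of $r_0$ is a positive matrix-valued measure $\mathfrak m$. Its absolutely continuous part is $\gtrsim\ip z^{-3}\pi_{b(z)}$. This gives the first inequality in (4), and the second is the Cauchy--Schwarz inequality.

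For (2), let $\mathcal E=y\cdot\nabla$ and $w_0=(\mathcal E-1)r_0=-\nu_b/r_0$. We have $\mathcal E(f*\zeta)=(\mathcal Ef)*\zeta+f*\zeta_1$, where $\zeta_1=\operatorname{div}(y\zeta)$ has mean zero. So $(\mathcal E-1)r=w_0*\zeta+r_0*\zeta_1$ is bounded with all its derivatives. The remaining claims in (2) are immediate. Applying $\mathcal E$ once more and using $|w_0|\lesssim\ip z^{-1}$, we also find
\begin{equation}\label{yy}
y\cdot\nabla^2r(y)\,y=\mathcal E(\mathcal E-1)r\lesssim1 .
\end{equation}
This argument works for any kernel in $C_0^\infty$.

For (5), write
\[
-\nabla r(y)\cdot\nabla V^a(Ly')=\int\frac{\zeta(y-z)}{r_0(z)}\sum_{i\le a,\ i\not\le b(z)}\big(-\pi^i\pi_{b(z)}z\big)\cdot\nabla V_i(Ly'^i)\,dz .
\]
Here $|\pi_bz-y'|\le3\sqrt{\nu_b}$, while $|y'^i|\ge(M'-2)\sqrt{\nu_b}$ by \eqref{sep}. For large $M$, Assumptions~\ref{C} and~\ref{Rep} show that each summand is $\gtrsim L^{-2}|y'^i|^{-1}$. If $|y|\ge R_0$, then $b(z)\ne a$, so the sum is not empty.\qed

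\subsubsection*{Proof of Lemma~\ref{mono}}

By Lemma~\ref{graf}(3), $\gamma$ involves $V_i$ only at distances at least $2L$ from the origin. So $\gamma$ and all its $y$-derivatives are $\lesssim L^{-2}$.

By \eqref{gen} and \eqref{DD}, the Heisenberg derivative of $B_\sigma$ is $\sigma\Theta+\mathcal R$. The remainder $\mathcal R$ is the sum of
\[
-\tfrac\sigma4L^{-3}\Delta^2r,\qquad-\sigma\nabla r\cdot\nabla w,\qquad-i\theta'[|qp|^2,B_\sigma],\qquad-\sigma\one(|Y_s|>L)\nabla r\cdot\nabla V^a,
\]
and of $\sigma\gamma$ when $\Theta=Q$. For the second kind, the term with $w$ is absent and $qp^a$ replaces $qp$. Thus
\begin{equation}\label{rem}
\pm\mathcal R\lesssim e_\sigma(s)(1+p^2)+\one(|Y_s|>L).
\end{equation}
Since $B_1=\cO(1)$, part 1 follows from \eqref{rem} and \eqref{Y}.

For part 2, let $\mathfrak d=iL[B_\sigma,\cdot\,]$ and $\mathcal N=Q+(\epsilon^2/L+L^{-2})(1+p^2)$. We claim that
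\begin{equation}\label{dom}
\pm\mathfrak d(p^2)\lesssim1+p^2,\qquad\pm\mathfrak d\mathcal N\lesssim L^\vartheta\mathcal N,\qquad\pm\mathfrak d^2\Theta\lesssim L^\vartheta\mathcal N .
\end{equation}
The first bound follows from Lemma~\ref{graf}(2). For the others, put $\mathsf G=\nabla^2r=\mathfrak m*\zeta$. Then
\[
\mathfrak df(y)=\sigma\nabla r\cdot\nabla f,\qquad\mathfrak d\Pi=-\sigma\mathsf G\Pi-\epsilon\nabla r+\tfrac{i\sigma}{2L}\nabla\Delta r .
\]
The bounded matrix function $\mathsf G^\sharp=\sum_{|\alpha|\le2}\mathfrak m*|\partial^\alpha\zeta|$ satisfies
\[
\pm\partial^\alpha\mathsf G\le\mathsf G^\sharp,\qquad(\partial^\alpha\mathsf G)^2\lesssim\mathsf G^\sharp\qquad(|\alpha|\le2),
\]
the second by the Cauchy--Schwarz inequality. Expand $\mathfrak dQ$ and $\mathfrak d^2Q$ by Leibniz' rule. Every remaining factor $\Pi$ stands next to some $\partial^\alpha\mathsf G$. Every factor $\Pi$ that has disappeared leaves a function of size $\epsilon+1/L$. So
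\[
\pm\mathfrak d^kQ\lesssim L^{-1}\big(\Pi\cdot\mathsf G^\sharp\Pi+\epsilon^2+L^{-2}\big),\qquad k=1,2 .
\]

Let $0\le\tilde\zeta\in C_0^\infty$ be equal to $1$ on the unit ball. From $|\partial^\alpha\zeta|\lesssim(1-|z|^2)^{-4}\zeta$ we get $|\partial^\alpha\zeta|\lesssim L^\vartheta\zeta+L^{-1}\tilde\zeta$. Hence
\[
\mathsf G^\sharp\lesssim L^\vartheta\mathsf G+L^{-1}\mathfrak m*\tilde\zeta .
\]
By \eqref{yy} for the kernel $\tilde\zeta$, $\Pi\cdot(\mathfrak m*\tilde\zeta)\Pi\lesssim1+p^2$. Together with $|\mathfrak d^2\gamma|\lesssim L^{-2}$, this proves \eqref{dom}.

The group $e^{i\tau A}$ is a flow on $X$ times a phase, and it preserves $\cS$. Since $\lambda\ge L^{\vartheta-1}$, \eqref{dom} and Gronwall's inequality show that, for bounded $\tau$, conjugation by it changes the forms $\mathcal N$ and $1+p^2$ by at most a constant factor. It also commutes with $Y_s$.

Write $h(z)=\int\hat h(\tau)e^{i\tau z}d\tau$ and $C(\tau)=e^{i\tau A}Ce^{-i\tau A}$. By Duhamel's formula, the Heisenberg derivative of $F(A)$ is $\lambda^{-1}\mathcal T(\sigma\Theta+\mathcal R)$, where, with $\tau=\tau_1+\tau_2$,
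\[
\mathcal T(C)=\iint\hat h(\tau_1)\hat h(\tau_2)\,e^{i\tau A/2}\Big[\int_{-1/2}^{1/2}C(\beta\tau)\,d\beta\Big]e^{i\tau A/2}\,d\tau_1d\tau_2 .
\]
By \eqref{rem} and \eqref{Y}, $|\ip{\mathcal T(\mathcal R)}|\lesssim e_\sigma\|\Psi\|_n^2$.

The operator $h(A)Ch(A)$ is given by the same formula, with the square bracket replaced by
\[
\tfrac12C\big(\tfrac{\tau_1-\tau_2}2\big)+\tfrac12C\big(\tfrac{\tau_2-\tau_1}2\big).
\]
The Taylor expansions of the two brackets at $0$ agree to first order. By \eqref{dom}, it follows that
\[
|\ip{\mathcal T(\Theta)-h(A)\Theta h(A)}|\lesssim\lambda^{-2}L^{\vartheta-2}\ip{\mathcal N}.
\]
This proves part 2.\qed

\section{The Hamiltonian}\label{appB}

\subsubsection*{Proof of Lemma~\ref{en}}

By the usual bounds on creation and annihilation operators, $\Phi(f)$ maps $\Dom\Lambda^{k+1/2}$ to $\Dom\Lambda^k$ with norm $\lesssim\|\omega^{-1/2}\ip\omega^{k+1}f\|$. For $f=u_t$ this norm is $\lesssim\ip t^{1/2}$, so $Y_t=\cO(t^{1/2})$. For a scalar function $f$,
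\begin{equation}\label{conj}
\cW(f\,qp)\,\HF\,\cW(f\,qp)^*=\HF-\Phi(\omega f\,qp)+\|\omega^{1/2}f\|^2|qp|^2 .
\end{equation}
If $f\in L^2$ and $|f|\le2\omega^{-1/2}|\rho|$, the right side maps $\Dom\Lambda^{k+1}$ to $\Dom\Lambda^k$ with a bound independent of $f$. Taking powers, we see that $\cW(\pm f\,qp)$ is uniformly bounded on each $\Dom\Lambda^n$. This covers $G_t^{\pm1}$.

Now take $f=\one(\omega>\epsilon)\omega^{-1/2}\rho$. The operators $\cW(f\,qp)(1+\frac12p^2+\HF)\cW(f\,qp)^*$ are isomorphisms from $\Dom\Lambda^{k+1}$ to $\Dom\Lambda^k$, with uniformly bounded inverses. As $\epsilon\to0$ they converge in norm to $1+H-V$, which is therefore an isomorphism too. The Weyl relations give \eqref{free} for $\epsilon>0$, and it survives the limit. The function $\theta'=-\int_0^\infty\rho^2\cos\omega t\,d\omega$ is Schwartz because $\rho$ is even.

Since $V$ is bounded on each $\Dom\Lambda^k$, $H$ is self-adjoint and $\Dom H^n=\Dom\Lambda^n$. The same is true of $H-I_a$. The propagator of $H-I_a+w$ exists on each $\Dom\Lambda^n$ by the Dyson series. It is uniformly bounded there, because $\|[(H-I_a+C)^n,w]\Psi\|\lesssim\ip t^{-2}\|\Psi\|_n$. The moment bounds follow by induction on $|\alpha|$, since the multiple commutators of $H$ with $x$ are $\cO(1)$, and since $xG_t=G_t(x+Y_t)$.\qed

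\subsubsection*{Proof of Lemma~\ref{red}}

In polar coordinates $\fk=L^2(S^2;\mathbb C^2)$, and
\[
A_l=\Phi\big((2\omega)^{-1/2}F\,\mathbf n_l\big),\qquad F=(8\pi/3)^{1/2}\omega\hat\phi,
\]
with three real orthonormal vectors $\mathbf n_l$. Put $\varkappa=\sum e_j^2/m_j$ and $\mathbf j=\sum e_jp_j/m_j$. Then
\[
H_{\rm PF}=\sum_j\frac{p_j^2}{2m_j}-\mathbf j\cdot A+\Big(\HF+\frac\varkappa2A^2\Big)+V .
\]
We may assume $\varkappa>0$. The bracket is the Hamiltonian of a linear field. In each of the three channels its frequency operator is $\tilde\omega=(\omega^2+\varkappa|F\rangle\langle F|)^{1/2}$.

The resolvent formula for the square root shows that $\omega^{-1/2}(\tilde\omega-\omega)\omega^{-1/2}$ is positive, with trace at most $\varkappa\Gamma_0/2$, where $\Gamma_0=\|F/\omega\|^2<\infty$. By Shale's theorem \cite{Sh}, a bounded symplectic map $T$ is unitarily implemented on Fock space when $T^*T-1$ is Hilbert--Schmidt. So a unitary operator transforms the bracket into $d\Gamma(\tilde\omega)$ plus a constant, and $A_l$ into $\Phi((2\tilde\omega)^{-1/2}F\,\mathbf n_l)$.

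The perturbation determinant is
\[
d(\omega)=1+\frac\varkappa2\int_\R\frac{F(\omega')^2/\omega'}{\omega'-\omega-i0}\,d\omega' .
\]
It is smooth with bounded derivatives, tends to $1$ at infinity, and satisfies $d(-\omega)=\overline{d(\omega)}$. It has no zeros: $\operatorname{Im}d\ne0$ where $F\ne0$, and $d\ge1$ where $F=0$. So the spectral measure of $F$ for $\tilde\omega$ is $F^2|d|^{-2}d\omega$. A real unitary operator therefore maps $(\tilde\omega,F)$ to $(\omega,F/|d|)$.

We obtain \eqref{H} with
\[
\rho=(4\pi/3)^{1/2}\hat\phi/|d|,\qquad qp=\sum_l\mathbf j_l\mathbf n_l,\qquad p^2:=\sum_jp_j^2/m_j-2\|\rho\|^2|\mathbf j|^2 .
\]
The last form is positive definite, because $|\mathbf j|^2\le\varkappa\sum p_j^2/m_j$ and
\[
2\|\rho\|^2=\ip{F,\tilde\omega^{-2}F}=\frac{\Gamma_0}{1+\varkappa\Gamma_0}<\frac1\varkappa .
\]
It defines the metric on $X$. The subspace $X^i$ is the orthogonal complement of the collision plane of the corresponding potential. Assumptions~\ref{C} and~\ref{Rep} do not depend on the choice of metric.\qed

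\end{document}
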